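\documentclass{amsart}
\usepackage{amssymb}
\title{Casson towers, Whitney towers\\ and a geometric description of the solvable filtration}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem*{thm1}{Theorem 1}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmAp}{Theorem A$'$}
\newtheorem*{cor1}{Corollary 1}
\newtheorem*{cor2}{Corollary 2}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\Cas}{\mathfrak{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Wh}{\operatorname{Wh}}

\begin{document}

\begin{abstract}
Ray showed that a knot bounding a Casson tower of type $(2,n)$ in $B^4$ is $n$--solvable. We show that such a knot bounds a symmetric grope of height $n+2$, and that this height is optimal. We then pass in the opposite direction, from solvability to geometry. For every $h\in\frac12\Z_{\geq0}$, a knot or link is $h$--solvable if and only if it bounds a symmetric Whitney tower of height $h+2$; this proves the converse of a theorem of Cochran--Orr--Teichner. We also give a homological characterization of the knots and links which bound gropes of height $h+2$, and show that they include all $(h+\frac12)$--solvable ones. In particular, the grope, Whitney tower and solvable filtrations have the same intersection.
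\end{abstract}

\maketitle

\section{Introduction}

A knot in $S^3$ is \textit{slice} when it is the boundary of a smoothly embedded disk in $B^4$, and knots modulo slice knots form the concordance group $\mathcal{C}$. There are two ways to approximate a slice disk. One may keep the disk and replace $B^4$ by a 4--manifold whose second homology is hard to see from the disk complement. This leads to the \textit{solvable filtration} $\{\F_h\}$ of Cochran--Orr--Teichner \cite{COT}. Or one may keep $B^4$ and replace the disk by a 2--complex. This leads to the \textit{grope} and \textit{Whitney tower} filtrations $\{\G_h\}$ and $\{\W_h\}$ of \cite{COT}, and to Ray's \textit{Casson tower} filtrations $\{\Cas_n\}$, $\{\Cas_{2,n}\}$ and $\{\Cas^\pm_{2,n}\}$ \cite{Ray}. Ray also introduced an enlargement $\G_{2,n}$ of $\G_{n+2}$. Definitions are recalled in Section \ref{defns}. Throughout, $n\geq 0$ is an integer and $h\in\frac12\Z_{\geq0}$.

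The known general comparisons all lead from geometry to solvability.

\begin{thm1}\
\begin{itemize}
\item[(a)] $\G_{h+2}\subseteq\W_{h+2}\subseteq\F_h$ \cite[Theorems 8.11 and 8.12]{COT}, \cite[Corollary 2]{Sch}.
\item[(b)] $\Cas_{n+2}\subseteq\G_{n+2}\subseteq\G_{2,n}$ and $\Cas_3\subseteq\Cas_{2,n}\subseteq\G_{2,n}\subseteq\F_n$ \cite[Theorems A and 2.9, Corollary 3.4]{Ray}.
\item[(c)] $\Cas_3\subseteq\G_{n+2}$ for all $n$ \cite[Corollary 7.1]{CP}.
\end{itemize}
\end{thm1}

We sharpen these inclusions and prove converses to them.

\begin{thmA}For all $n$ and $h$,
\begin{itemize}
\item[(i)] $\Cas_{2,n}\subseteq\G_{2,n}=\G_{n+2}$,
\item[(ii)] $\W_{h+2}=\F_h$,
\item[(iii)] $\F_{h+1/2}\subseteq\G_{h+2}$,
\item[(iv)] $\G_{h+2}=\F_h$ if $h\leq 3/2$,
\item[(v)] neither $\Cas^+_{2,n}$ nor $\Cas^-_{2,n}$ is contained in $\F_{n+1/2}$.
\end{itemize}
\end{thmA}

Part (i) obtains the grope of Theorem 1(c) from a Casson tower of height two, and part (v) shows that its height cannot be raised even by one half. Parts (iii) and (iv) come from the following exact description of the grope filtration. An $h$--solution is the data witnessing membership in $\F_h$; see Definition \ref{solution}.

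\begin{thmB}Let $n=\lfloor h\rfloor$. The following are equivalent for a knot $K$.
\begin{itemize}
\item[(a)] $K\in\G_{h+2}$.
\item[(b)] $K$ has an $h$--solution $(V,\Delta,\{L_i,D_i\})$ such that each $[D_i]$ maps to zero in $H_2(\pi/\pi^{(n+1)})$, where $\pi=\pi_1(V-\Delta)$.
\end{itemize}
\end{thmB}

Cha--Powell record as unknown whether the grope and solvable filtrations have the same intersection \cite[Section 7]{CP}. Theorem 1(a) and Theorem A(iii) settle this.

\begin{cor1}$\bigcap_h\G_h=\bigcap_h\W_h=\bigcap_h\F_h$.\end{cor1}

Since $\Cas_{2,n+1}\subseteq\F_{n+1}$, part (v) gives the following, which Ray proved for $n=0$.

\begin{cor2}For all $n$, $\Cas_{2,n+1}\neq\Cas_{2,n}$ and $\Cas^\pm_{2,n+1}\neq\Cas^\pm_{2,n}$.\end{cor2}

Parts (i)--(iii) of Theorem A, and Theorem B, also hold for links. For links with enough components we determine exactly which inclusions are equalities:
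$$\Cas_{2,n}(m)\subsetneq\G_{2,n}(m)=\G_{n+2}(m)\subsetneq\W_{n+2}(m)=\F_n(m).$$
The second strict inclusion is due to Otto \cite{Otto}. For knots, we do not decide whether $\G_{h+2}=\F_h$ when $h\geq2$, whether $\Cas_{2,n}=\G_{n+2}$, or whether knots in $\Cas_3$ are topologically slice.

Converses to Theorem 1(a) were known at the lowest levels, where solvability is detected by classical invariants; see \cite[Section 8]{COT} for knots with $h\leq\frac12$ and \cite{Mar} for links with $h=0$. Related constructions are those of Conant--Schneiderman--Teichner \cite{CST}, who improve immersed gropes to embedded ones in the setting of the lower central series, and of Davis \cite{Dav}, who builds tall symmetric Whitney towers for links in homology spheres. Our geometric tools are dual surfaces and contraction, from \cite[Chapters 1 and 2]{FQ}, and a version of Schneiderman's passage between capped gropes and Whitney towers \cite{Sch}. The main observation is that removing a surface does not change a solvable quotient of the fundamental group, provided that the surface has a dual lying deep enough in the derived series. This lets us build embedded gropes on the surfaces of a solution, one stage at a time. Although the statements are smooth, the proofs use Freedman's disk embedding theorem, in simply connected manifolds only.

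\subsection{Organization of the paper}
Section \ref{defns} contains definitions and the topological results we quote. Parts (i) and (ii) of Theorem A are proved in Section \ref{towers}. Theorem B and part (iii) are proved in Section \ref{char}, and parts (iv) and (v) in Section \ref{examples}. Section \ref{links} treats links.

\section{Notation and definitions}\label{defns}

Manifolds are oriented, and smooth unless called topological. We write $\nu F$ for a regular neighborhood of $F$; the \textit{exterior} of $F$ is the closure of the complement of $\nu F$. The derived series of a group $P$ is denoted $P^{(k)}$.

A connected space $Y$ mapping to $X$ is \textit{$k$--deep in $X$} if the image of $\pi_1(Y)$ lies in $\pi_1(X)^{(k)}$. A loop is $(k+1)$--deep if and only if it bounds a $k$--deep map of a compact connected surface. An immersed surface, closed or with framed boundary, is \textit{framed} if its (relative) normal Euler number is zero. Adding a local kink changes this number by $\pm2$.

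\subsection{Casson towers}
A \textit{kinky handle} is a regular neighborhood of a generically immersed disk. It has a framed attaching curve, and a framed \textit{standard curve} for each double point. A Casson tower of height one is a kinky handle, and the height is raised by attaching kinky handles to all standard curves of the top stage. A tower retracts to a 2--complex, its \textit{core}. See \cite[Section 2.1]{Ray} for details. We will use one model. If $N\subseteq S^3$ is a solid torus with core $\eta$, then $N\times[0,1]$ is a kinky handle with one kink. Its attaching curve is the untwisted Whitehead double $\Wh(\eta)\times\{1\}$ and its standard curve is $\eta\times\{0\}$, both 0--framed. The sign of the clasp determines the sign of the kink.

\begin{definition}[\cite{Ray}]A knot lies in $\Cas_n$ if it bounds a Casson tower of height $n$ in $B^4$. It lies in $\Cas_{2,n}$ if it bounds a tower of height two whose standard curves are $n$--deep in the complement of the core. It lies in $\Cas_{2,n}^+$ (resp.\ $\Cas_{2,n}^-$) if, in addition, all first stage kinks are positive (resp.\ negative).\end{definition}

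\subsection{Filtrations of the knot concordance group}

\begin{definition}\label{solution}An \textit{$h$--solution} for $K$ consists of a compact connected 4--manifold $V$ with $\partial V=S^3$ and $H_1(V)=0$, a properly embedded disk $\Delta$ bounded by $K$, and closed connected framed surfaces $L_1,D_1,\dots,L_r,D_r$ embedded in $V-\Delta$, such that
\begin{enumerate}
\item the surfaces form a basis of $H_2(V)$, and are disjoint except that $L_i$ meets $D_i$ transversely in one point;
\item each $L_i$ is $\lceil h\rceil$--deep and each $D_i$ is $\lfloor h\rfloor$--deep in $V-\Delta$.
\end{enumerate}
The knots with an $h$--solution form $\F_h$.\end{definition}

This is the usual embedded form of the definition in \cite{COT}; compare \cite[Definition 2.2 and Remark 2.3]{Ray}. The exterior of $\Delta$ is an $(h)$--solution, in the sense of \cite{COT}, for the zero surgery $M_K$. Note that $V$ is spin.

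A \textit{symplectic basis} of a connected surface with at most one boundary circle is a system of simple closed curves $\alpha_j,\beta_j$, forming a homology basis, which are disjoint except for one crossing of each $\alpha_j$ with $\beta_j$.

\begin{definition}A \textit{grope} of height $0$ is a circle. For an integer $k\geq0$, a grope of height $k+1$ is a compact connected surface with one boundary circle, with gropes of height $k$ attached along a symplectic basis. For height $k+\frac32$, one curve of each pair $\alpha_j,\beta_j$ receives a grope of height $k+1$ instead. Embedded gropes are always \textit{framed}: each surface above the first stage is framed, relative to the framing of its boundary given by the previous stage.

A knot lies in $\G_h$ if it bounds an embedded grope of height $h$ in $B^4$. It lies in $\G_{2,n}$ if it bounds an embedded grope of height two such that pushoffs of symplectic bases of the second stage surfaces are $n$--deep in the complement of the grope.\end{definition}

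We allow surfaces of genus zero; this is harmless, as trivial handles can be added locally. A framed grope has the standard neighborhood in $\mathbb{R}^3\times\mathbb{R}$, and hence has disjoint parallel copies. A \textit{cap} is an embedded disk attached along a basis curve, framed in the same sense.

\begin{definition}A \textit{Whitney tower} of integer height $k$ bounded by $K$ has $k$ stages. The first is a generically immersed disk bounded by $K$. Each later stage consists of framed immersed Whitney disks which pair all intersections and self-intersections within the previous stage, and whose interiors miss all earlier stages. A tower of height $k+\frac12$ has $k+1$ stages, but the interiors of the last may meet stage $k$. A knot lies in $\W_h$ if it bounds a Whitney tower of height $h$ in $B^4$.\end{definition}

\subsection{Tips and duals}\label{tips}
Let $X$ be a spin 4--manifold. A framed curve in $\partial X$ is \textit{even} if the spin structure extends over a 2--handle attached along it. An immersed surface bounded by an even curve has even Euler number, so local kinks make it framed.

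Given disjoint curves in $\partial X$, a \textit{dual} for one of them is a closed connected surface embedded in $\partial X$ which meets that curve transversely once and misses the others. Similarly, given a properly embedded surface $F$ in a 4--manifold $M$, a \textit{dual} for a component of $F$ is a closed connected surface embedded in $M$ which meets that component transversely once and misses the others. Duals may intersect each other.

Suppose $M$ is spin, $F$ is framed, and each component of $F$ has at most one boundary circle. The boundary of the exterior of $F$ contains $F\times S^1$. Given symplectic bases, the \textit{tips} of $F$ are the disjoint curves $\alpha_j\times\{1\}$ and $\beta_j\times\{-1\}$, framed by $F\times\{\pm1\}$. If $\beta_j'$ is parallel to $\beta_j$ in $F$, then $\beta_j'\times S^1$ is dual to the tip over $\alpha_j$, and symmetrically. We call these the \textit{dual tori}.

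\textit{We always choose the trivialization $F\times S^1$ so that all tips are even.} To see that this is possible, note that the framing of the tip over a basis curve $\gamma$ agrees with the one given by the torus $\gamma\times S^1$. The spin structure defines a quadratic form $q$ on $H_1(\gamma\times S^1;\Z/2)$, whose value on a simple closed curve is zero exactly when that curve is even. The meridian $m$ is even, since it bounds a framed normal disk in $M$. So $q(s+m)=q(s)+1$ for any section $s$. Changing the trivialization by a class in $H^1(F,\partial F)$ adds arbitrary multiples of the meridians to the tips, which proves the claim.

We will often \textit{tube into a dual} (the Norman trick). Let $p$ be a double point of immersed surfaces $A$ and $B$, possibly equal. Let $R$ be a closed embedded framed surface which meets the surfaces under discussion only in one point of $B$. Remove disks from $A$ and $R$ at these two points, and join the resulting circles by the normal circle bundle of an arc in $B$. This removes $p$, creates no new double point, and preserves Euler numbers. If $A$ and $R$ are $k$--deep, so is the new surface.

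\subsection{The topological category}
We use normal bundles and transversality for locally flat surfaces \cite[Sections 9.3 and 9.5]{FQ}. We also use the simply connected disk embedding theorem \cite[Theorem 5.1A]{FQ}, in the following form. Let $f_j$ be framed immersed disks with disjoint embedded boundaries in the boundary of a simply connected 4--manifold. Suppose there are framed immersed spheres $g_j$ with $f_i\cdot g_j=\delta_{ij}$ and $g_i\cdot g_j=0$. Then the framed curves $\partial f_j$ bound disjoint locally flat framed disks.

\begin{lemma}\label{caps}Let $X$ be a compact simply connected spin 4--manifold. Disjoint even curves in $\partial X$ which have duals bound disjoint locally flat framed disks in $X$.\end{lemma}

\begin{proof}The curves bound immersed disks, which local kinks make framed. The duals are homologous to immersed spheres, which can be framed since $X$ is spin. All intersection numbers among these spheres vanish, because their classes come from $\partial X$.\end{proof}

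A \textit{topological} grope or Whitney tower is the image of a smooth one under a topological embedding of its regular neighborhood. The next lemma is known; see \cite[Remark 2.19]{Cha}.

\begin{lemma}\label{smoothing}If $K$ bounds a topological grope (resp.\ Whitney tower) in a compact contractible topological 4--manifold $Z$ with $\partial Z=S^3$, then it bounds a smooth one of the same height in $B^4$.\end{lemma}

\begin{proof}By Freedman's theorem, $Z$ is homeomorphic to $B^4$ relative to the boundary \cite{FQ}. Build the regular neighborhood from a neighborhood of $K$ using handles of index at most two, where the 2--complex meets each 2--handle only in its core, a disk within one surface. By Quinn's handle straightening theorem \cite[Theorem 2.2.2]{Q}, we may assume that the 0-- and 1--handles are smoothly embedded. A smooth manifold homeomorphic to an open 2--handle contains a smooth Casson handle with the same framed attaching curve \cite[Proposition 2.2.4]{Q}, \cite[Theorem 5.2]{Gom}. In a Casson handle the attaching curve bounds framed gropes of every height \cite[Proposition 3.1]{Ray}, and hence Whitney towers of every height \cite[Corollary 2]{Sch}. Replace each core by a sufficiently tall grope (resp.\ tower), and discard the stages that are not needed.\end{proof}

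\section{Gropes, Whitney towers and the solvable filtration}\label{towers}

We first show how to realize depth by embedded gropes. Parts (i) and (ii) of Theorem A will then follow as Propositions \ref{g2n} and \ref{whitney}.

\begin{lemma}\label{kernel}Let $F$ be a properly embedded surface in a connected 4--manifold $M$, and suppose each component has a dual which is $d$--deep in $M$. Then $\pi_1(M-F)\to\pi_1(M)$ is onto, with kernel contained in $\pi_1(M-F)^{(d+1)}$. Consequently, for $k\leq d+1$, a subspace of $M-F$ which is $k$--deep in $M$ is $k$--deep in $M-F$.\end{lemma}

\begin{proof}Put $P=\pi_1(M-F)$. By general position the map is onto, and its kernel $N$ is normally generated by meridians. The preimage of $\pi_1(M)^{(d)}$ is $H=P^{(d)}N$. Each meridian bounds a punctured dual, so $N\subseteq[H,H]$. The groups $H$ and $N$ have the same image in the solvable group $P/P^{(d)}$. That image is therefore perfect, and so trivial. Hence $H=P^{(d)}$ and $N\subseteq P^{(d+1)}$.\end{proof}

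\begin{lemma}\label{tubes}Let $M$ be the exterior of a properly embedded surface in a compact simply connected 4--manifold $\widehat M$. Let $F\subseteq M$ be a compact surface, properly embedded in $\widehat M$, whose components have duals in $M$. Fix $k$. One can add 1--handles to the components of $F$, in $M$ and away from the duals, so that $\widehat M-F$ becomes simply connected. This preserves homology classes, Euler numbers, and the property of being $j$--deep in $M$ for each $j\leq k$.\end{lemma}

\begin{proof}The finitely generated group $P=\pi_1(\widehat M-F)$ is normally generated by meridians $m_i$ of the components $F_i$. These bound punctured duals, so $P$ is perfect. Thus each member $g$ of a finite generating set lifts to $\pi_1(M-F)^{(k)}$. For each $i$ and $g$, add an orientation compatible 1--handle to $F_i$ along an arc which leaves $F_i$ along the base path of $m_i$, follows this lift, and returns along the base path. By general position the arcs are disjoint and miss the duals.

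The effect on $P$ is to impose the relations $[m_i,g]=1$ \cite{Boy}. The quotient is generated by the central elements $m_i$ and is perfect, so it is trivial. Each handle contributes two curves to $F_i$. One is its belt circle, which is null-homotopic in $M$, and the other is $k$--deep.\end{proof}

\begin{proposition}\label{extension}Let $X$ be a compact connected spin 4--manifold, and let $\gamma_j\subseteq\partial X$ be disjoint even curves with duals $R_j$ which are $d$--deep in $X$. Suppose $\gamma_j$ is $k_j$--deep, where $k_j\in\{d,d+1\}$. Then the framed curves $\gamma_j$ bound disjoint embedded gropes in $X$, of heights $k_j$ and with framed first stages.

Suppose also that $X$ is the exterior of a properly embedded surface in a simply connected manifold $\widehat X$, and that the $\gamma_j$ and $R_j$ lie in $\partial\widehat X$. Then the gropes can be chosen to have simply connected complement in $\widehat X$.\end{proposition}

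\begin{proof}We induct on $d$, ignoring curves with $k_j=0$. Each $\gamma_j$ bounds a $(k_j-1)$--deep generically immersed surface $F_j$, which we make framed by local kinks. We may assume these surfaces are products in a collar of $\partial X$. Copies of the duals at distinct levels of the collar are disjoint and framed, and each copy of $R_j$ meets $F=\bigcup F_j$ in a single point of $F_j$. Remove every double point of $F$ by tubing into such a copy, keeping one copy of each $R_j$ unused. Since $k_j-1\leq d$, the $F_j$ are now disjoint, embedded, framed and $(k_j-1)$--deep, and they have $d$--deep duals. If $\widehat X$ is given, apply Lemma \ref{tubes} to make $\widehat X-F$ simply connected. This finishes the proof when $d=0$.

For $d\geq1$, let $X'$ be the exterior of $F$ in $X$. By Lemma \ref{kernel}, $F_j\times S^1$ is $(k_j-1)$--deep in $X'$. So the tips of $F_j$ are even and $(k_j-1)$--deep, and their dual tori are $(d-1)$--deep. Apply the inductive hypothesis to the tips in $X'$, and attach the resulting gropes to $F$.\end{proof}

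\begin{proposition}\label{g2n}$\Cas_{2,n}\subseteq\G_{2,n}=\G_{n+2}$ for all $n$.\end{proposition}

\begin{proof}By Theorem 1(b), it suffices to show that $\G_{2,n}\subseteq\G_{n+2}$. Take a height two grope as in the definition of $\G_{2,n}$. Let $M$ be the exterior of its first stage $\Sigma$, and let $A_j,B_j\subseteq M$ be the second stage surfaces, with boundaries $\alpha_j\times\{1\}$ and $\beta_j\times\{-1\}$ in $\Sigma\times S^1$. They are $n$--deep in $M$.

Remove from the torus $\beta_j\times S^1$ a thin annulus around $\partial B_j$, and glue in two parallel copies of $B_j$. Pushed slightly into $M$, this closed surface $A_j^*$ is a dual for $A_j$. It is $n$--deep, since its fundamental group is generated by those of the two copies of $B_j$. Construct duals for the $B_j$ symmetrically.

By Lemma \ref{kernel}, the circle bundles $A_j\times S^1$ and $B_j\times S^1$ are $n$--deep in the exterior of the height two grope. Hence so are the tips of the second stage and their dual tori. Proposition \ref{extension}, with $d=k_j=n$, attaches gropes of height $n$ to all the tips.\end{proof}

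We need two more lemmas for the Whitney tower filtration.

\begin{lemma}\label{simply}If $K$ has an $h$--solution, it has one with $V$ simply connected. If the given solution satisfies condition (b) of Theorem B, so does the new one.\end{lemma}

\begin{proof}Put $n=\lfloor h\rfloor$, and let $U\subseteq V$ be the complement of $\Delta$ and all $L_i$ and $D_i$. The group $\pi_1(U)$ maps onto the perfect group $\pi_1(V)$. So there are finitely many disjoint circles $c_j$ which normally generate $\pi_1(V)$ and are $(n+2)$--deep in $U$. They bound $(n+1)$--deep immersed surfaces $Y_j\subseteq U$, whose interiors miss the circles.

Frame $c_j$ using its inward normal in $Y_j$ and a trivialization of the normal bundle of $Y_j$, and do surgery on all the $c_j$. The resulting manifold $V'$ is simply connected. Each $Y_j$ closes up to a framed surface which meets the belt sphere of the $j$th surgery once and misses the other belt spheres. Tubing into parallel belt spheres makes these closed surfaces disjoint and embedded. Together with the belt spheres they form new pairs $L_i,D_i$, which are $(n+1)$--deep. Each surgery raises the Euler characteristic by two. So the old and new pairs span a unimodular sublattice of full rank in $H_2(V')$, and thus form a basis. Finally, $\pi_1(V'-\Delta)$ is a quotient of $\pi_1(V-\Delta)$, so the conditions on the old surfaces persist.\end{proof}

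The following is the contraction of \cite[Section 2.3]{FQ}, keeping track of Whitney disks; compare \cite{Sch}.

\begin{lemma}\label{contract}Let $F$ be a connected framed surface with one boundary circle and with disjoint caps on a symplectic basis. Let $N$ be a regular neighborhood of this capped surface, and let $P$ be a surface meeting $N$ in finitely many normal disks of the caps. After finger moves on $P$ within $N$, the curve $\partial F$ bounds a framed embedded disk $E\subseteq N-P$. The new double points of $P$ are paired by disjoint framed embedded Whitney disks in $N$. Their interiors miss $P$ and are transverse to $E$.\end{lemma}

\begin{proof}Write $N=D^2\times[-1,1]\times[-1,1]$, with height coordinate $z$ and time coordinate $t$, and let $E=D^2\times\{0\}\times\{0\}$. For each handle of $F$ take two clasped arcs $p,q\subseteq D^2\times[-1,1]$, lying in perpendicular vertical planes. The arc $q$ stands on the bottom face and stays in $z<0$. The arc $p$ hangs from the top face and passes under $q$. In the standard model, $F$ lies at $t=0$ and is obtained by tubing $E$ along the part of each $p$ with $z\leq0$. One cap is a cross-section of the tube, and the other is the vertical disk between the tube and $E$. Their normal disks are $p\times[-1,1]$ and $q\times[-1,1]$. Thus $P\cap N$ consists of horizontal translates of these disks.

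Change $P$ so that, as $|t|$ decreases from $1$ to $0$, the copies of $p$ rise vertically into the region $z>0$. Now $P$ misses $E$. Each copy of $p$ passes through each copy of the corresponding $q$ at two times $\pm t_0$. The vertical segments joining these two arcs at the times $|t|\leq t_0$ sweep out a Whitney disk, which meets $E$ once. It is framed by the constant horizontal direction of $p$. Different pairs of arcs cross over different points of $D^2$, so the Whitney disks are disjoint and their interiors miss $P$. Both $E$ and $F$ are framed by the $t$ direction.\end{proof}

\begin{proposition}\label{whitney}$\W_{h+2}=\F_h$ for all $h$.\end{proposition}

\begin{proof}By Theorem 1(a) we need only show that $\F_h\subseteq\W_{h+2}$. Put $n=\lfloor h\rfloor$, and take an $h$--solution with $V$ simply connected.

\smallskip\noindent\textbf{Step 1}: We extend the surfaces to gropes. Let $\widehat M$ be $V$ with small balls around the points $L_i\cap D_i$ removed, and let $F\subseteq\widehat M$ be the union of the punctured surfaces $L_i^\circ$ and $D_i^\circ$. Parallel copies of $D_i$ and $L_i$ are duals for $L_i^\circ$ and $D_i^\circ$, and they are $n$--deep in $\widehat M-\Delta$. By Lemma \ref{tubes} we may assume that $\widehat M-F$ is simply connected. By Lemma \ref{kernel}, $L_i^\circ\times S^1$ is $\lceil h\rceil$--deep and $D_i^\circ\times S^1$ is $n$--deep in the exterior of $\Delta\cup F$. Apply Proposition \ref{extension} to the tips, with $d=n$. Then $L_i^\circ$ and $D_i^\circ$ become the first stages of disjoint gropes of heights $\lceil h\rceil+1$ and $n+1$. These miss $\Delta$ and have simply connected complement in $\widehat M$.

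\smallskip\noindent\textbf{Step 2}: The tips of the top stages are even and have dual tori. Lemma \ref{caps}, applied to the exterior of the gropes in $\widehat M$, gives disjoint locally flat caps for all of them. The caps may meet $\Delta$. After a small topological isotopy, $\Delta$ meets a neighborhood of the capped gropes only in normal disks of the caps. This neighborhood is a standard smooth model, within which we now work.

\smallskip\noindent\textbf{Step 3}: We trade stages of the gropes for stages of a Whitney tower, whose first stage is $\Delta$. Suppose inductively that the capped gropes meet the tower only where their caps cross the interiors of disks of stage $s$. Apply Lemma \ref{contract} in a thin neighborhood of each top stage surface and its caps. The disks $E$ are caps for gropes with one stage fewer. The disks of stage $s$ acquire double points, and we declare the Whitney disks pairing them to be of stage $s+1$. The new caps meet the tower only in these Whitney disks. The neighborhoods used met the old tower only in stage $s$, so the interiors of the new Whitney disks miss all earlier stages. Finger moves preserve framings.

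Do this $\lceil h\rceil+1$ times for the gropes on the $L_i^\circ$, and $n+1$ times for the gropes on the $D_i^\circ$. After the small balls are put back, $L_i$ and $D_i$ have become framed embedded spheres $S_i$ and $S_i'$, which meet in one point. The sphere $S_i$ meets the tower only in stage $\lceil h\rceil+2$, and $S_i'$ only in stage $n+2$. At this point every double point of the tower is paired.

\smallskip\noindent\textbf{Step 4}: Write $S^2=H_+\cup H_-$ as a union of hemispheres. A neighborhood of $S_i\cup S_i'$ is $(S^2\times H_+)\cup(H_+\times S^2)\subseteq S^2\times S^2$. The tower meets it in disks $\{x\}\times H_+$ and $H_+\times\{y\}$, where $x$ and $y$ are interior points of $H_-$. Replace this neighborhood by the ball $H_-\times H_-$, and these disks by $\{x\}\times H_-$ and $H_-\times\{y\}$. Framings are preserved, since the factor spheres of $S^2\times S^2$ are framed. The only new intersections are between stages $\lceil h\rceil+2$ and $n+2$, and these are permitted in a tower of height $h+2$.

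The resulting topological manifold $Z$ satisfies $V\cong Z\,\#\,r(S^2\times S^2)$, where $b_2(V)=2r$. So $Z$ is contractible, and Lemma \ref{smoothing} completes the proof.\end{proof}

\section{Characterization of knots in $\G_{h+2}$}\label{char}

\begin{proof}[Proof of Theorem B]Write $\Gamma=\pi/\pi^{(n+1)}$.

We begin with (a)$\Rightarrow$(b), which refines \cite[Theorem 8.11]{COT}. Use the notation $\Sigma,A_j,B_j,A_j^*$ from the proof of Proposition \ref{g2n}, where now $A_j$ and $B_j$ are the first stages of gropes of heights $\lceil h\rceil+1$ and $n+1$. Push $\alpha_j$ a short way along its second stage surface, staying inside $\nu\Sigma$. Do surgery on the resulting circles, using the framings given by the second stage surfaces. This produces a simply connected manifold $V$ with $b_2(V)=2\operatorname{genus}(\Sigma)$. The surface attached to $\alpha_j$ is cut into a cap for $\alpha_j$ and a closed framed surface $L_j$. Compress $\Sigma$ along the caps to obtain a disk $\Delta$, and put $D_j=A_j^*$. These surfaces intersect as required, so they form a basis of $H_2(V)$. The higher stages of the grope show that $L_j$ is $\lceil h\rceil$--deep and $D_j$ is $n$--deep. In $V-\Delta$, the surface $D_j$ is homologous to the torus $\beta_j\times S^1$. Since $\beta_j\times\{-1\}$ is $(n+1)$--deep, the map from this torus to $K(\Gamma,1)$ factors through a circle up to homotopy. Hence $[D_j]$ vanishes in $H_2(\Gamma)$.

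Now assume (b). Write $L=\bigcup L_i$ and $D=\bigcup D_i$.

\smallskip\noindent\textbf{Step 1}: By Lemmas \ref{simply} and \ref{tubes}, we may assume that $V$ and $V-L$ are simply connected. Let $X_1$ be the exterior of $\Delta\cup L$. The $D_i$ are $n$--deep duals for the $L_i$. So Lemma \ref{kernel} identifies $\pi_1(X_1)/\pi_1(X_1)^{(n+1)}$ with $\Gamma$, and shows that $L_i\times S^1$ is $\lceil h\rceil$--deep in $X_1$.

\smallskip\noindent\textbf{Step 2}: We replace each $D_i$ by a homologous surface with a symplectic basis $\{a_k,y_k\}$ in which every $y_k$ is $(n+1)$--deep in $X_1$. No condition is placed on the $a_k$.

Choose a wedge of circles $\Theta$ and a map $\Theta\to X_1$ which is onto on fundamental groups. Put $\Phi=\pi_1(\Theta)$ and $\Psi=\ker(\Phi\to\Gamma)$. The inclusion of the punctured surface $D_i^\circ=D_i\cap X_1$ factors through $\Theta$ up to homotopy. Its boundary word $w$ represents the image of $[D_i]$ under Hopf's isomorphism
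$$H_2(\Gamma)\cong(\Psi\cap[\Phi,\Phi])/[\Phi,\Psi].$$
By hypothesis, $w=\prod[u_k,s_k]$ with $u_k\in\Phi$ and $s_k\in\Psi$. This expression gives a new map of a once punctured surface to $X_1$, with the same boundary as $D_i^\circ$. The two are homologous relative to the boundary, because $H_2(\Theta)=0$. The curves corresponding to the $s_k$ are $(n+1)$--deep, and they form a cut system, that is, they are disjoint and have connected planar complement.

Make the new maps generic immersions. Resolve each self-intersection by replacing two crossing disks with an oriented annulus. Different surfaces have algebraic intersection zero, so we can remove their intersections in pairs, by tubing one surface along an arc in the other. Finally, apply Lemma \ref{tubes} in the exterior of $L$, with parallel copies of the $L_i$ as duals. Each of these operations preserves homology classes, and adds a handle whose belt circle is null-homotopic in $X_1$. Adjoining the belt circles to the cut system, we obtain a cut system $\{y_k\}$ of $(n+1)$--deep curves. Extend it to a symplectic basis.

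Close up the new surfaces with normal disks of $L$, and call them $D_i$ again. They are disjoint and embedded, and they are framed because $[D_i]^2=0$. They meet $L$ as before, and $V-(L\cup D)$ is simply connected.

\smallskip\noindent\textbf{Step 3}: Let $X_2$ be the exterior of $\Delta\cup L\cup D$. Its boundary contains
$$\partial\nu(L_i\cup D_i)=(L_i^\circ\times S^1)\cup(D_i^\circ\times S^1),$$
where the gluing interchanges the two circle factors. Apply Lemma \ref{kernel} to the surfaces $D_i^\circ\subseteq X_1$, with parallel copies of the $L_i$ as duals. It shows that in $X_2$ the tips over the $y_k$ are $(n+1)$--deep, and $L_i^\circ\times S^1$ is $\lceil h\rceil$--deep.

Consider the family consisting of the tips over the $y_k$ and all tips of the $L_i^\circ$. The latter have $n$--deep dual tori. For $y_k\subseteq D_i^\circ$, choose a properly embedded arc $\sigma_k\subseteq D_i^\circ$ which crosses $y_k$ once, misses the rest of the cut system, and ends at $\pm\sqrt{-1}\in S^1=\partial D_i^\circ$. Then
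$$(\sigma_k\times S^1)\cup(L_i^\circ\times\{\pm\sqrt{-1}\})$$
is an $n$--deep dual, within this family, for the tip over $y_k$. Proposition \ref{extension} with $d=n$ gives disjoint gropes in $X_2$, of height $n+1$ on the $y_k$ and of height $\lceil h\rceil$ on the tips of the $L_i^\circ$. It also arranges that the complement in $V$ of $L\cup D$ and these gropes is simply connected.

The remaining tips, namely those over the $a_k$ and those of the top stages, still have their dual tori. Lemma \ref{caps} gives disjoint locally flat caps for all of them. Let $C_k$ be the cap on $a_k$, and make $\Delta$ transverse to the $C_k$.

\smallskip\noindent\textbf{Step 4}: We build a topological grope bounded by $K$ which misses $D\cup\bigcup C_k$. Use polar coordinates $\nu D-D=D\times(0,2]\times S^1$. In this region, $C_k$ is $a_k\times(0,2]\times\{1\}$. Disjoint parallel copies of the grope on $y_k$ appear as annuli $y\times(0,2]\times\{-1\}$, with $y$ parallel to $y_k$ in $D$. Disjoint parallel copies of $L_i$, with its higher stages, appear as annuli $\{x\}\times(0,2]\times S^1$, with $x$ near $L_i\cap D_i$.

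For each point of $\Delta\cap C_k$, choose a separate curve $y$ parallel to $y_k$. The torus $T=y\times\{1\}\times S^1$ meets $C_k$ once. Tube $\Delta$ into $T$ along an arc in $C_k$, using disjoint arcs for different points. This turns $\Delta$ into an embedded surface $\Sigma$ which misses $D\cup\bigcup C_k$. A symplectic basis of $\Sigma$ consists of two curves on each torus $T$, namely
$$y\times\{1\}\times\{-1\}\qquad\text{and}\qquad\{u\}\times\{1\}\times S^1,\quad\text{where }u\in y-a_k.$$

To the first curve, attach the parallel copy of the height $n+1$ grope which leaves $T$ in the outward radial direction. For the second, choose an arc $\tau$ in $(D_i-\bigcup a_l)\times(0,2]$ as follows. It leaves $(u,1)$ in the inward direction, travels at radius less than $1$ to a line $\{x\}\times(0,2]$ with $x$ near $L_i\cap D_i$, and then follows that line outward. This is possible because $D_i-\bigcup a_l$ is connected. The arcs lie in a 3--manifold, so those for different tori can be chosen disjoint. The annulus $\tau\times S^1$, followed by the parallel copy of $L_i^\circ$ and its higher stages, is a grope of height $\lceil h\rceil+1$.

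These gropes have disjoint interiors, and their interiors miss $\Sigma$, $D$ and the $C_k$. It remains to check framings. Along the first curve, the normal field tangent to $T$ is the angular direction, which gives the framing of the tip over $y_k$. Along the second, the normal field tangent to $T$ is $S^1$--invariant. It extends invariantly over $\tau\times S^1$, ending in a constant vector tangent to $D_i$ at $x$. That vector extends over the copy of $L_i^\circ$ because $L_i$ is framed. We have therefore built a grope of height $h+2$.

\smallskip\noindent\textbf{Step 5}: Compress $D_i$ along the caps $C_k$, so close to $D\cup\bigcup C_k$ that the resulting framed spheres $S_i$ miss the grope of Step 4. Compressing the capped grope on $L_i$ from the top down gives a sphere which meets $S_i$ once and misses the other $S_j$. Hence $V-\bigcup S_i$ is simply connected. Surgery on the $S_i$ gives a simply connected topological manifold with boundary $S^3$ and Euler characteristic one. It is contractible and contains our grope, so Lemma \ref{smoothing} gives (a).\end{proof}

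We obtain part (iii) of Theorem A.

\begin{corollary}\label{half}$\F_{h+1/2}\subseteq\G_{h+2}$ for all $h$.\end{corollary}

\begin{proof}Put $n=\lfloor h\rfloor$. An $(h+\frac12)$--solution is an $h$--solution in which each $D_i$ is $(n+1)$--deep, after interchanging $L_i$ and $D_i$ if $h$ is an integer. The map from such a surface to $K(\pi/\pi^{(n+1)},1)$ is null-homotopic.\end{proof}

\section{Examples and properties}\label{examples}

For knots, the condition in Theorem B can always be achieved at low heights. The proof adjoins solutions of equations to the group, as in Levine's algebraic closure \cite{Lev}.

\begin{proposition}\label{low}$\G_{h+2}=\F_h$ for $h\leq3/2$.\end{proposition}

\begin{proof}Take an $h$--solution. If $h<1$, then $H_2(\pi/\pi^{(1)})=H_2(\Z)=0$, and Theorem B applies.

Suppose $\lfloor h\rfloor=1$. Let $\mathcal{A}=\pi^{(1)}/\pi^{(2)}$, a finitely generated module over $\Z[t^{\pm1}]$, where $t$ acts through conjugation by a meridian $\mu$. Since $H_1(\pi)$ is cyclic, $(t-1)\mathcal{A}=\mathcal{A}$. By Nakayama's lemma, some $p(t)=\sum p_kt^k$ with $p(1)=1$ annihilates $\mathcal{A}$.

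Let $a_j,b_j\in\pi^{(1)}$ be the images of standard generators of the groups $\pi_1(D_i)$. For each $j$, take the connected sum of $V$ with $S^1\times S^3$, introducing a generator $x_j$. Then do surgery on a circle representing
$$b_j^{-1}\prod_k\mu^{-k}x_j^{p_k}\mu^{k}.$$
Do all this away from $\Delta$ and the surfaces. Since $p(1)=1$, the new manifold has trivial first homology. Its Euler characteristic is unchanged, so the old surfaces still form a basis of the second homology. We thus have a new $h$--solution, with group $\pi'$ and module $\mathcal{A}'=\pi'^{(1)}/\pi'^{(2)}$. The new relations give $x_j\in\pi'^{(1)}$, and $b_j=p(t^{-1})x_j$ in $\mathcal{A}'$.

The class of $D_i$ in $H_2(\pi'/\pi'^{(2)})$ is the image of a sum of terms $a_j\wedge b_j$ in $\Lambda^2\mathcal{A}'=H_2(\mathcal{A}')$. Conjugation acts trivially on the homology of a group, so $a\wedge t^{-k}x$ and $t^ka\wedge x$ have the same image. Hence $a_j\wedge b_j$ has the same image as $p(t)a_j\wedge x_j=0$. Now apply Theorem B.\end{proof}

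We next show that the height in Theorem A(i) is optimal. We follow the strategy of Cochran--Teichner \cite{CT}, with examples adapted to Casson towers. For the rest of this section, solutions for zero surgeries are meant in the sense of \cite{COT}, $\rho$ is the von Neumann $\rho$--invariant, and $P_r^{(k)}$ is the rational derived series of a group $P$. We quote three results.
\begin{enumerate}
\item[(R1)] There are a ribbon knot $J$ and $n$--deep curves $\eta_1,\dots,\eta_m$ in $S^3-J$ such that, for every $(n)$--solution $W$ of $M_J$, some $\eta_i$ is not in $\pi_1(W)_r^{(n+1)}$ \cite[Theorem 4.3]{CT}. (For $n=0$, take a meridian.)
\item[(R2)] There is a constant $c$ with $|\rho(M_J,\phi)|<c$ for every homomorphism $\phi$ defined on $\pi_1(M_J)$. This is the Cheeger--Gromov estimate; see \cite[Section 2]{CT}.
\item[(R3)] If $\Gamma$ is poly-(torsion-free abelian), $\Gamma^{(n+1)}=1$, and $\phi\colon\pi_1(M_K)\to\Gamma$ extends over an $(n+\frac12)$--solution, then $\rho(M_K,\phi)=0$ \cite[Theorem 4.2]{COT}.
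\end{enumerate}

\begin{proposition}\label{sharp}For every $n$, each of $\Cas^+_{2,n}$ and $\Cas^-_{2,n}$ contains a knot which is not in $\F_{n+1/2}$.\end{proposition}

\begin{proof}Fix an integer $N\geq 3c/2$, and take $N$ copies of each $\eta_i$, with disjoint tubular neighborhoods in $S^3-J$. For each copy $\eta$, let $v=\Wh(\eta)$, let $u$ be a small meridian of $v$, and let $u^*$ be a smaller meridian of $u$. Band each small unknot $\Wh(u^*)$ to $J$, by bands which miss disjoint spanning disks of these unknots. The result $J'$ is isotopic to $J$ in the complement of the curves $v$. Zero surgery on all the curves $u$ and $v$ gives $S^3$ again. Let $K$ be the image of $J'$.

Cancelling $u$ against $v$ carries $u^*$ to $v$, and preserves its 0--framing. So $K$ is a band sum of $J$ with the curves $\Wh(\Wh(\eta))$. Moving into $B^4$, first undo the bands. Next, use the model in Section \ref{defns} to let each $\Wh(\Wh(\eta))$ bound a height two Casson tower in $\nu\eta\times I$, with standard curve $\eta$. Finally, cap off $J$ with a ribbon disk. This gives a height two Casson tower for $K$. Its standard curves are $n$--deep in a copy of $S^3-J$ which misses the core. Giving all the $\Wh(u^*)$ the same clasp, we get $K\in\Cas^+_{2,n}$ or $K\in\Cas^-_{2,n}$, as we please.

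Let $U$ be the cobordism from $M_J$ to $M_K$ given by 0--framed 2--handles along the curves $u$ and $v$. It is spin and has signature zero. By the symmetry of the Whitehead link, $u$ is a Whitehead double of a meridian $\mu$ of $J'$, clasped once with $v$. So $u$ and $v$ are null-homotopic in $M_J$: undo their mutual clasp, and then the clasp of each. These homotopies and the cores of the handles form spheres $\widehat u$ and $\widehat v$. Spheres from different copies are disjoint. With suitable base paths, each pair has equivariant intersection matrix
$$Q_\eta=\begin{pmatrix}\varepsilon(2-\mu-\mu^{-1})&1\\1&\varepsilon'(2-\eta-\eta^{-1})\end{pmatrix}.$$
The signs $\varepsilon$ and $\varepsilon'$ are determined by the clasps of $\Wh(u^*)$ and $v$. Choose the clasps of the curves $v$ so that $\varepsilon'=\varepsilon$.

Suppose $M_K$ has an $(n+\frac12)$--solution $W$, and put $P=\pi_1(W\cup U)$. Then $W\cup U$ is an $(n)$--solution for $M_J$. Indeed, its second homology is the direct sum of $H_2(W)$ and the span of the new spheres. Since $\eta\in P^{(n)}$, the spheres $\widehat v$ extend the Lagrangian of $W$ over $\Z[P/P^{(n)}]$, with duals $\widehat u$. Let $\Gamma=P/P_r^{(n+1)}$. By (R2) and (R3), the $L^2$--signature of $U$ satisfies
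$$\Bigl|\sum_\eta\operatorname{sign}^{(2)}_\Gamma Q_\eta\Bigr|=|\rho(M_J,\phi)-\rho(M_K,\phi)|<c,$$
where $\phi$ denotes the maps to $\Gamma$.

To estimate the terms we may assume $\varepsilon=1$; the other case reverses all signatures. The element $\mu$ has infinite order in $\Gamma$, so $2-\mu-\mu^{-1}$ is positive and injective on $\ell^2\Gamma$. Thus $Q_\eta$ is positive on a subspace of von Neumann dimension one, and its signature is nonnegative. Now suppose $\eta\neq1$ in the torsion-free group $\Gamma$. The spectral subspaces on which $2-\mu-\mu^{-1}>1$ and $2-\eta-\eta^{-1}>1$ each have dimension $2/3$, the proportion of the circle on which $2-2\cos\theta>1$. On a nonzero vector $(x,y)$ in their direct sum, the form $Q_\eta$ exceeds $\|x+y\|^2$. Its signature is therefore at least $\frac43-\frac23=\frac23$. By (R1), this applies to all $N$ copies of some $\eta_i$. The sum is then at least $2N/3\geq c$, a contradiction.\end{proof}

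Propositions \ref{low} and \ref{sharp} complete the proof of Theorem A.

\section{Generalization to links}\label{links}

The definitions of Section \ref{defns} extend to $m$--component links, and to string links by taking closures. The components must bound disjoint Casson towers, disjoint gropes, or disjoint disks $\Delta$ in a solution. The first stage of a Whitney tower consists of $m$ immersed disks. Depth is measured in the complement of all the cores, gropes or disks together. We write $\F_h(m)$, and so on, for the resulting sets. The inclusions of Theorem 1 hold for links \cite{COT,Sch,Ray,CP}.

\begin{thmAp}Theorem B holds for links. Moreover, for all $n$, $h$ and $m\geq1$,
\begin{itemize}
\item[(i)] $\Cas_{2,n}(m)\subseteq\G_{2,n}(m)=\G_{n+2}(m)$,
\item[(ii)] $\W_{h+2}(m)=\F_h(m)$,
\item[(iii)] $\F_{h+1/2}(m)\subseteq\G_{h+2}(m)$.
\end{itemize}
\end{thmAp}

\begin{proof}No argument in Sections \ref{defns}--\ref{char} uses the connectedness of $K$ or $\Delta$.\end{proof}

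Ray showed that the Milnor invariants of a link in $\Cas_{2,n}(m)$ vanish up to length $2^{n+2}$ \cite[Section 6]{Ray}. An argument of the kind used by Freedman--Teichner \cite{FT} gives more.

\begin{proposition}\label{milnor}If the components of a link bound disjoint Casson towers of height two in $B^4$, then all its Milnor invariants vanish.\end{proposition}

\begin{proof}Let $X$ be the exterior of the first stage disks. By duality, $H_1(X)$ is free on the meridians, and $H_2(X)$ is generated by the linking tori of the double points. The two generators of such a torus are meridians, conjugate up to inversion by the corresponding standard curve. That curve bounds a second stage disk in $X$. So each torus has cyclic image in $\pi_1(X)$, and $H_2(\pi_1(X))=0$.

By Stallings' theorem \cite{Sta}, the meridian map from the free group to $\pi_1(X)$ is an isomorphism on all lower central series quotients. It factors through the link group, whose nilpotent quotients are generated by the meridians. Hence the meridian map to the link group is also an isomorphism on these quotients. This is equivalent to the vanishing of all Milnor invariants \cite{Mil}.\end{proof}

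\begin{corollary}For $m\geq2^{n+3}$,
$$\Cas_{2,n}(m)\subsetneq\G_{2,n}(m)=\G_{n+2}(m)\subsetneq\W_{n+2}(m)=\F_n(m).$$\end{corollary}

\begin{proof}Let $H_k$ be the $(k+1)$--fold iterated Bing double of the Hopf link, which has $2^{k+2}$ components. Otto \cite{Otto} shows that $H_k$ is $k$--solvable, and that a nonzero Milnor invariant of length $2^{k+2}$ prevents it from bounding gropes of height $k+2$. Add split unknots to reach $m$ components. Then $H_n$ shows that the second inclusion is strict. The link $H_{n+1}$ lies in $\G_{n+2}(m)$ by Theorem A$'$(iii), but not in $\Cas_{2,n}(m)$ by Proposition \ref{milnor}.\end{proof}

\end{document}
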